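\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathcal C}
\def\hC{\widehat{\mathcal C}}
\def\D{\mathcal D}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\x{\mathbf x}
\def\GR{\mathrm{G}(\C)}
\def\EXR{\mathrm{EX}(\C)}
\def\ARR{\mathrm{AR}(\C)}
\def\op{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Ker}{Ker}
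\DeclareMathOperator{\Coker}{Coker}

\begin{document}

\title[Relations for Grothendieck groups of orders]{Relations for Grothendieck groups of Cohen-Macaulay rings and orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Auslander's conjecture that a complete Cohen-Macaulay local ring has finite representation type when the relations of its Grothendieck group are generated by Auslander-Reiten sequences. The proof applies to all orders over such rings, in any dimension and with any residue field. For an isolated singularity of infinite representation type, we show that the group of all relations modulo the Auslander-Reiten relations has infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $(R,\m,k)$ is a commutative complete Cohen-Macaulay local ring of dimension $d$, and $\Lambda$ is an $R$-order, that is, a module-finite $R$-algebra which is maximal Cohen-Macaulay over $R$. The case $\Lambda=R$ is the one of main interest. Write $\md\Lambda$ for the category of finitely generated left $\Lambda$-modules, and $\C$ for the full subcategory of those which are maximal Cohen-Macaulay over $R$. The order $\Lambda$ is of \emph{finite representation type} if the set $\ind\C$ of isomorphism classes of indecomposable objects is finite. It is an \emph{isolated singularity} if $M_\p$ is $\Lambda_\p$-projective for all $M\in\C$ and all primes $\p\ne\m$. For $\Lambda=R$ this has the usual meaning.

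Let $\GR$ be the free abelian group on $\ind\C$. An exact sequence $0\to Z\to Y\to X\to0$ in $\C$ gives a relation $[X]+[Z]-[Y]\in\GR$. These relations generate a subgroup $\EXR$, and $\GR/\EXR$ is the Grothendieck group $K_0(\C)=K_0(\md\Lambda)$. The relations given by Auslander-Reiten (AR) sequences generate a subgroup $\ARR$ of $\EXR$. The following theorem goes back to Butler, Auslander-Reiten and Yoshino; see \cite{E19} for the present generality.

\begin{theorem}[\cite{B81,AR86,Y90}]\label{Butler}
For an order of finite representation type, $\EXR=\ARR$.
\end{theorem}

The converse is a conjecture of Auslander. Our main result proves it with no further hypothesis, and measures the failure of the equality in infinite type.

\begin{theorem}\label{main}
Let $\Lambda$ be an order over a complete Cohen-Macaulay local ring.
\begin{enumerate}
\item If $\EXR=\ARR$, or merely $\EXR\otimes_\Z\Q=\ARR\otimes_\Z\Q$, then $\Lambda$ is of finite representation type.
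\item If $\Lambda$ is an isolated singularity of infinite representation type, then the abelian group $\EXR/\ARR$ has infinite rank.
\end{enumerate}
\end{theorem}

The conjecture was known for Artin algebras (Auslander \cite{A84}), for complete one-dimensional domains and orders of finite global dimension (Auslander-Reiten \cite{AR86}), and for Gorenstein isolated singularities with algebraically closed residue field (Hiramatsu \cite{H17}). For a commutative isolated singularity, Kobayashi \cite{Ko17} showed that the rational equality in (1) leaves only finitely many indecomposable summands of \emph{syzygies} of objects of $\C$. Enomoto \cite{E19} extended this, and the Gorenstein case, to orders. Zhou-Zhu \cite{ZZ26} recently gave a criterion for Hom-finite extriangulated categories; note that $\C$ is not Hom-finite if $d>0$.

We deduce Theorem \ref{main} from a statement about the AR quiver. Here $\tau$ is the AR translation.

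\begin{theorem}\label{quiver}
Let $\Lambda$ be an isolated singularity. If the AR quiver of $\C$ has only finitely many connected components and only finitely many non-periodic $\tau$-orbits, then $\Lambda$ is of finite representation type.
\end{theorem}

For finite dimensional algebras over a perfect field, Chang-Tang \cite{CT26} have shown that the first condition alone suffices. We use neither their theorem nor the second Brauer-Thrall conjecture. Instead we show that, outside a finite set, a quiver as in Theorem \ref{quiver} consists of pieces which resemble either tubes or the preprojective and preinjective components of hereditary algebras. From a piece of either kind we then construct more modules than the quiver can contain.

\section{Proof of Theorem \ref{quiver}}

In this section $\Lambda$ is an isolated singularity. We write $\ell$ for length over $R$ and $\Omega$ for syzygy, and ``almost all'' means all but finitely many.

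We recall some standard facts \cite{A86,AB89,I08,Y90}. The category $\C$ is Krull-Schmidt and has AR sequences. The modules $\underline{\Hom}(M,N)$ of homomorphisms modulo projectives have finite length for $M,N\in\C$. The functor $(-)^\vee=\Hom_R(-,\omega_R)$ is an exact duality with the corresponding category for $\Lambda^{\op}$, which is again an isolated singularity. Thus $\C$ has enough injective objects, and they form $\add\Lambda^\vee$. By the existence of Cohen-Macaulay approximations and duality, $\C$ has weak cokernels and its AR quiver $\Gamma$ is locally finite.

For a non-projective $X\in\ind\C$, let $0\to\tau X\to E_X\to X\to0$ be the AR sequence and $r_X\in\GR$ its relation. For $Y\in\ind\C$, let $\mu(Y,M)$ be the multiplicity of $Y$ in $M$, and put $\delta(Y)=\ell(\End Y/\rad\End Y)$. With $\Irr=\rad/\rad^2$, one has
\begin{equation}\label{val}
\ell\Irr(Y,X)=\mu(Y,E_X)\,\delta(Y)=\ell\Irr(\tau X,Y),\qquad\delta(\tau X)=\delta(X).
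\end{equation}
Call a vertex of $\Gamma$ \emph{special} if it is projective, injective, or a neighbour of such a vertex. There are finitely many special vertices, and \eqref{val} gives
\begin{equation}\label{shift}
E_{\tau^{-1}X}\cong\tau^{-1}E_X\quad\text{if $X$ is not special.}
\end{equation}

\subsection{Reduction modulo parameters}

Our first lemma is proved by the method of Iyengar-Takahashi \cite{IT16}. We give the details because we need it for all orders.

\begin{lemma}\label{ann}
There is an integer $s\ge1$ such that $\m^s\Ext^1_\Lambda(M,N)=0$ for all $M\in\C$ and $N\in\md\Lambda$.
\end{lemma}

\begin{proof}
Call a class $\mathcal X\subseteq\md\Lambda$ \emph{bounded} if there are $n,s$ with $\m^s\Ext^i_\Lambda(X,-)=0$ for all $X\in\mathcal X$ and $i\ge n$. For a single module $X$, the class $\add X$ is bounded since $\Omega^dX\in\C$. Boundedness passes to direct summands, and from two terms of short exact sequences to the third.

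We claim that $\md\Lambda$ is bounded. If not, choose a two-sided ideal $I$ maximal such that $\md A$ is not bounded, where $A=\Lambda/I$. A module killed by a product of two ideals is an extension of modules killed by the factors, so $A$ is a prime ring. Its center is a complete local domain. By Cohen's structure theorem, and the Cohen-Gabber theorem \cite{GO08} in positive characteristic, such a domain is finite and generically separable over a regular local subring $Q$. Hence $A$ becomes a separable algebra over the fraction field of $Q$. Clearing denominators in a separability idempotent, we find $0\ne c\in Q$ such that $c\cdot1_X$ factors $A$-linearly through $A\otimes_QX$ for every $X\in\md A$. Choose also $0\ne c'\in Q$ such that $c'\cdot1_A$ factors through a free $Q$-module, and put $e=\dim Q$. In the spectral sequence
\[
\Ext_A^p(\Tor^Q_q(A,X),N)\Longrightarrow\Ext_Q^{p+q}(X,N),
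\]
the rows $q>0$ are killed by $c'$ and the abutment vanishes in degree $e+1$. So $(c')^e$ kills $\Ext_A^{e+1}(A\otimes_QX,-)$, and $b=c(c')^e$ kills $\Ext_A^{e+1}(X,-)$ for every $X$.

Put $X'=\Omega_A^{e+1}X$. Then $b$ is regular on $X'$ and kills $\Ext^1_A(X',-)$. The pullback of a syzygy sequence of $X'$ along $b$ therefore splits, and its middle term is an $A$-syzygy of $X'/bX'$. Both $\md(A/bA)$ and $\add A$ are bounded. Hence the modules $X'$ form a bounded class, and so do the modules $X$. This contradiction proves the claim.

It remains to lower the degree. By descending induction on $j$, applied to the classes $\mathcal X=\Omega^j\C$, it suffices to show the following. If $\mathcal X\subseteq\C$ and $\m^s$ kills $\Ext^1(\Omega X,-)$ for all $X\in\mathcal X$, then some power of $\m$ kills $\Ext^1(X,-)$ for all $X\in\mathcal X$.

Take exact sequences in $\C$
\[
0\to\Omega X\to P\to X\to0,\quad 0\to\Omega X\to I_1\to L\to0,\quad 0\to\Lambda\to I_0\to L_0\to0
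\]
with $P$ projective and $I_0,I_1$ injective. For $a\in\m^s$, the map $a\cdot1_{\Omega X}$ factors through a free module. Consequently $a\cdot1_L$ factors through $\add(L_0\oplus\Lambda^\vee)$. Thus a power of $\m$ independent of $X$ kills $\Ext^1(L,-)$. The pushout of the first two sequences gives an exact sequence $0\to P\to I_1\oplus X\to L\to0$, so $\Ext^1(X,-)$ is a quotient of $\Ext^1(L,-)$.
\end{proof}

Fix $s$ as in Lemma \ref{ann} for both $\Lambda$ and $\Lambda^{\op}$, and a system of parameters $y_1,\dots,y_d$ in $\m^s$. Put
\[
\x=(y_1^2,\dots,y_d^2),\qquad\overline M=M/\x M,\qquad\rho(M)=\ell(\overline M).
\]
The functor $M\mapsto\overline M$ is exact on $\C$, so $\rho$ vanishes on $\EXR$. Also $\rho(M^\vee)=\rho(M)$. The next lemma is the usual Maranda-type argument (cf. \cite[Chapter 6]{Y90}).

\begin{lemma}\label{Maranda}
\begin{enumerate}
\item Let $f$ be a morphism in $\C$. If $\overline f$ is injective, then $f$ is injective and $\Coker f\in\C$. If $\overline f$ is bijective, so is $f$.
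\item If $M\in\C$ is indecomposable, so is $\overline M$.
\item A sufficiently long composite of non-isomorphisms between indecomposable objects of $\C$ with bounded $\rho$ is zero modulo $\x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the snake lemma and Nakayama's lemma, one parameter at a time.

For (2), put $M_i=M/(y_1^2,\dots,y_i^2)M$. Given a map $M\to M_i$, the obstruction to lifting its composite with $M_i\to M_{i-1}/y_iM_{i-1}$ to $M_{i-1}$ lies in $y_i\Ext^1(M,M_{i-1})=0$. Hence every $\varphi\in\End\overline M$ agrees modulo $(y_1,\dots,y_d)$ with some $\psi\in\End M$. One of $\psi$ and $1-\psi$ is invertible, so one of $\varphi$ and $1-\varphi$ is surjective. Thus $\End\overline M$ has no non-trivial idempotent.

Part (3) follows from (1), (2) and the Harada-Sai lemma.
\end{proof}

A covariant functor on $\C$ is \emph{coherent} if it is the cokernel of a morphism between representable functors. Since $\C$ has weak cokernels, coherent functors are closed under kernels, images and cokernels. Examples are $\Ext^1(T,-)$ for $T\in\C$, and $Y\otimes_\Lambda-$ for $Y\in\md\Lambda^{\op}$.

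\begin{lemma}\label{coherent}
A coherent functor is exact on almost all AR sequences.
\end{lemma}

\begin{proof}
Take a resolution $\Hom(X_2,-)\to\Hom(X_1,-)\to\Hom(X_0,-)\to G\to0$. The three representable functors are exact on any AR sequence which does not end in a summand of some $X_i$. By dimension shifting, so is $G$.
\end{proof}

\subsection{Cylinders}

The following notion covers the remote parts of both stable tubes and ray tubes. Let $e_1,e_2$ be the standard basis of $\Z^2$.

\begin{definition}
Let $\alpha\ge\beta\ge0$ be integers with $\alpha\ge1$, and put $h(a,b)=\alpha b-\beta a$. A \emph{cylinder} of type $(\alpha,\beta)$ is a family of modules $Z_z\in\ind\C$, indexed by the $z\in\Z^2$ with $h(z)\ge0$, with the following properties. We have $Z_{z+(\alpha,\beta)}=Z_z$, and for $h(z)\ge\beta$ there is an AR sequence
\[
0\to Z_z\to Z_{z+e_1}\oplus Z_{z+e_2}\to Z_{z+e_1+e_2}\to0\quad\text{with }Z_{z+e_1}\not\cong Z_{z+e_2}.
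\]
\end{definition}

We call $h(z)$ the \emph{level} of $z$. Modulo $(\alpha,\beta)$ there are at most $\alpha$ points of each level. In particular, replacing $(Z_z)$ by $(Z_{z+e_2})$ discards only finitely many modules.

For $h(z)\ge\beta$, any two irreducible maps $Z_z\to Z_{z+e_1}$ and $Z_z\to Z_{z+e_2}$ form a minimal left almost split map. Their pushout is therefore a commutative square of irreducible maps, which we call a \emph{square at $z$}. Conversely, every commutative square of irreducible maps between these four modules gives an AR sequence, so it is both a pushout and a pullback. The latter property passes to rectangles made of such squares, and it is preserved modulo $\x$.

\begin{lemma}\label{growth}
For a cylinder the following hold.
\begin{enumerate}
\item $\beta>0$, and there is $c>0$ such that $\rho(Z_z)-c\,h(z)$ is bounded.
\item If $Z_z\cong Z_{z'}$ and $h(z),h(z')\ge\beta$, then $h(z)=h(z')$.
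\item $\delta(Z_z)$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $\beta=0$. Then each row contains only finitely many modules. By successive pushouts form a long rectangle of height one. Both horizontal sides vanish modulo $\x$ by Lemma \ref{Maranda}(3). As the rectangle is a pullback modulo $\x$, its left side is bijective modulo $\x$. This side is irreducible, contradicting Lemma \ref{Maranda}(1).

By additivity, $\rho(Z_{z+e_1})-\rho(Z_z)$ depends only on the first coordinate of $z$, and $\rho(Z_{z+e_2})-\rho(Z_z)$ only on the second. Invariance under $(\alpha,\beta)$ now gives
\begin{equation}\label{linear}
\rho(Z_{(a,b)})=c\,h(a,b)+A(a)+B(b),
\end{equation}
where $A$ has period $\alpha$ and $B$ has period $\beta$. Since $\rho>0$, we have $c\ge0$. If $c=0$, then the two sides starting at the lower left corner of a large rectangle vanish modulo $\x$. This is impossible for a pullback.

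(2) Applying $\tau^{-n}$ gives $Z_{z+(n,n)}\cong Z_{z'+(n,n)}$ for $n\ge0$. Sum \eqref{linear} over $0\le n<\alpha\beta$ on both sides.

(3) By \eqref{val}, $\delta(Z_z)=\ell\Irr(Z_z,Z_{z+e_2})=\delta(Z_{z+e_2})$ for $h(z)\ge\beta$. There are only finitely many columns modulo $(\alpha,\beta)$.
\end{proof}

We next extract a system resembling the generalized tubes of Krause \cite{Kr98}. The difficulty is to make the maps periodic, as well as the modules.

\begin{lemma}\label{tube}
In a cylinder, after discarding finitely many modules, one can choose irreducible maps $u_z\colon Z_z\to Z_{z+e_1}$ for $h(z)\ge\beta$ and $v_z\colon Z_z\to Z_{z+e_2}$ for $h(z)\ge0$, depending only on $z$ modulo $(\alpha,\beta)$, such that
\begin{equation}\label{square}
u_{z+e_2}v_z=v_{z+e_1}u_z\quad\text{for }h(z)\ge\beta.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{growth} we may assume that modules of different levels are non-isomorphic. We read indices modulo $(\alpha,\beta)$. A \emph{solution of order $n\ge\beta$} consists of irreducible maps $u_z$ for $\beta\le h(z)<n+\alpha$ and $v_z$ for $0\le h(z)<n$, satisfying \eqref{square} for $\beta\le h(z)<n$. For $n=\beta$ there is no equation to satisfy.

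Given a solution of order $n$, we construct one of order $n+1$. Let $h(z)=n$ and $y=z+e_1$. We shall only change maps $v$ which start in the row of $z$, so the different points of level $n$ can be treated independently. Choose any irreducible $v_z$, and form the pushout $u'v_z=v'u_z$, where $v'\colon Z_y\to Z_{y+e_2}$. Let $l\ge0$ be maximal with $h(y+le_1)\ge0$, and write $u^j$ for a composite of $j$ consecutive maps $u$.

For $j<l$, every map $\gamma_j\colon Z_{y+je_1}\to Z_{y+e_2}$ is a non-isomorphism, so it has the form $\gamma'v_{y+je_1}+\gamma_{j+1}u_{y+je_1}$. The equations already established give $\gamma_ju^j=\gamma'u^jv_y+\gamma_{j+1}u^{j+1}$. Starting with $\gamma_0=v'$, we obtain
\[
v'=\theta v_y+\gamma u^l,\qquad\theta\in\End Z_{y+e_2},\quad\gamma\colon Z_{y+le_1}\to Z_{y+e_2}.
\]
If $l\ge1$, then $\gamma u^l\in\rad^2$, so $\theta$ is invertible. If $l=0$, take $\theta=1$ and $\gamma=v'-v_y$. After composing $u'$ and $v'$ with $\theta^{-1}$, we may assume $\theta=1$. Put $u_{z+e_2}=u'$, and replace
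\[
v_{y+je_1}\quad\text{by}\quad v_{y+je_1}+u^j\gamma u^{l-j}\qquad(0\le j\le l).
\]
The old equations remain valid, and \eqref{square} now holds at $z$. The new maps are irreducible: for $l=0$ the only one is $v'$, and for $l\ge1$ the corrections lie in $\rad^2$.

In this process no $u_z$ is ever changed. For $n\ge2\beta$ we have $l\ge1$, so from then on the class of each $v_z$ modulo $\rad^2$ is unchanged. Fix these maps $u_z$ and these classes. For each $n$, consider the families $(v_z)$ in the given classes which satisfy \eqref{square} for $h(z)<n$. They form a non-empty closed coset in $\prod_z\Hom(Z_z,Z_{z+e_2})$. This product is linearly compact because $R$ is complete. Hence the decreasing sequence of cosets has a common point.
\end{proof}

Lemma \ref{tube} will produce a module over $S=R[[t]]_{\m R[[t]]}$. We need to specialize such modules.

\begin{lemma}\label{special}
Let $M$ be a finitely generated $\Lambda\otimes_RS$-module on which $\x$ is a regular sequence, and let $Y_1,\dots,Y_m$ be right $\Lambda$-modules of finite length. Then there are a finite \'etale local $R$-algebra $R'$ and a $\Lambda\otimes_RR'$-module $M'$ such that $M'\in\C$ and
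\[
\ell_{R'}(Y_j\otimes_\Lambda M')=\ell_S(Y_j\otimes_\Lambda M)\qquad(1\le j\le m).
\]
\end{lemma}

\begin{proof}
Since $R$ is excellent, $R\to S$ is a regular homomorphism. By Popescu's theorem \cite{P86}, $S$ is a filtered colimit of smooth $R$-algebras $B$. By enlarging $B$ we mean passing to a later term of this system.

Say that a $B$-module has \emph{size $n$} if it has a filtration with $n$ factors, each isomorphic to $B/\m B$. If $B'$ is a $B$-algebra which is flat over $R$, then $\Tor^B_1(B/\m B,B')=\Tor^R_1(k,B')=0$. So base change to $B'$ preserves such filtrations.

Every $S$-module of length $n$ is extended from a module of size $n$ over some $B$. This follows by induction on $n$, because for a $B$-module $N$
\[
\Ext^1_S(S/\m S,N\otimes_BS)=\Ext^1_R(k,N\otimes_BS)=\varinjlim_{B'}\Ext^1_{B'}(B'/\m B',N\otimes_BB').
\]
Finitely presented modules which become isomorphic over $S$ do so at a finite stage. Thus a finitely generated $B$-module $N$ with $\ell_S(N\otimes_BS)=n$ acquires size $n$ when $B$ is enlarged.

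Write $M=M_B\otimes_BS$ with $M_B$ finitely generated over $\Lambda\otimes_RB$. After enlarging $B$, there is a complex $F=(F_2\to F_1\to F_0)$ of finite free $B$-modules with $H_0(F)=M_B$ and $H_1(F\otimes_BS)=0$. Then $H_1(F\otimes_BS/\x S)=\Tor_1^S(M,S/\x S)=0$. Enlarge $B$ so that the modules $Y_j\otimes_\Lambda M_B$, and the cokernels of the two maps of $F/\x F$, all have a size.

The non-zero smooth $k$-algebra $B/\m B$ has a residue field $k'$ which is finite and separable over $k$. Let $R'$ be the corresponding finite \'etale local $R$-algebra. By smoothness and completeness, $B\to k'$ lifts to $B\to R'$. Put $M'=M_B\otimes_BR'$. Base change to $S$ or to $R'$ turns size into length. This gives the required equalities. It also gives $H_1(F\otimes_BR'/\x R')=0$, since the length of this homology is the sum of the lengths of the two cokernels minus $\operatorname{rank}(F_0)\,\ell(R/\x R)$. Its quotient $\Tor_1^{R'}(M',R'/\x R')$ is the first Koszul homology of $\x$ on $M'$. Hence $M'\in\C$.
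\end{proof}

\begin{proposition}\label{nocylinder}
Suppose that for each $c$ only finitely many $X\in\ind\C$ satisfy $\rho(X)\le c\,\delta(X)$. Then $\C$ has no cylinder.
\end{proposition}

\begin{proof}
Suppose there is one, and choose maps as in Lemma \ref{tube}. Put $U_n=Z_{(0,n\beta)}=Z_{(\alpha,(n+1)\beta)}$. Let $i_n\colon U_n\to U_{n+1}$ be the composite of $\beta$ maps $v$, and $p_n\colon U_{n+1}\to U_n$ the composite of $\alpha$ maps $u$. For $n\ge1$ the equality
\begin{equation}\label{rectangle}
p_ni_n=i_{n-1}p_{n-1}
\end{equation}
comes from a rectangle of squares. So the maps $p_n$ induce isomorphisms between the kernels, and between the cokernels, of successive maps $i_n$.

The endomorphism $p_ni_n$ is radical. Letting $t$ act by it makes $U_n$ an $R[[t]]$-module. Put $U=\varprojlim(U_n,p_n)$. The action of $t$ on $U$ is the limit of the maps $i_n$. Inverse limits are exact on systems of finitely generated modules over the complete ring $R$ \cite{J72}. Hence $U/tU\cong\Coker i_0$, each member of $\x$ is a non-zerodivisor on $U$ modulo the previous ones, and $Y\otimes_\Lambda U=\varprojlim Y\otimes_\Lambda U_n$ for $Y\in\md\Lambda^{\op}$. As $U$ is $(\m,t)$-adically separated, it is finitely generated over $R[[t]]$ by \cite[Theorem 8.4]{M89}. Put $M=U\otimes_{R[[t]]}S$.

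Let $Y$ have finite length, and write $\lambda_Y=\ell(Y\otimes_\Lambda-)$. By Lemmas \ref{coherent} and \ref{growth}, the rectangle \eqref{rectangle} remains a pushout and a pullback under $Y\otimes_\Lambda-$ for $n\gg0$. So the kernel and cokernel of $t$ on $Y\otimes_\Lambda U$ are those of $Y\otimes i_n$ for $n\gg0$. For a finitely generated $R[[t]]$-module $N$ killed by a power of $\m$, one has $\ell_S(N\otimes S)=\ell(N/tN)-\ell(0:_Nt)$. Indeed, both sides are additive, and they agree on $k$ and on $k[[t]]$. Therefore
\begin{equation}\label{generic}
\ell_S(Y\otimes_\Lambda M)=\lambda_Y(U_{n+1})-\lambda_Y(U_n)\qquad(n\gg0).
\end{equation}
Taking $Y=\overline\Lambda$, we see that $\rho(U_{n+1})-\rho(U_n)$ is eventually a constant $c$. We have $c>0$ by Lemma \ref{growth}.

Let $X_1,\dots,X_r$ be the indecomposable objects with $\rho\le c\,\delta$. For $N\in\C$, let $\varphi(N)$ be the total length of those terms in an indecomposable decomposition of $\overline N$ which are isomorphic to no $\overline{X_i}$. For an indecomposable $\overline\Lambda$-module $L$ with minimal right almost split map $g\colon E\to L$, we have
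\[
\mu(L,\overline N)\,\delta(L)=\ell\Hom(N,L)-\ell\Hom(N,E)+\ell\Hom(N,\Ker g).
\]
By Matlis duality, $\varphi$ is thus a rational linear combination of finitely many functions $\lambda_{Y_j}$. Include $\overline\Lambda$ among the $Y_j$, and take $R'$ and $M'$ from Lemma \ref{special}. Let $k'$ be the residue field of $R'$. By Lemma \ref{Maranda}(2), $\varphi(U_n)=\rho(U_n)$ for $n\gg0$. So \eqref{generic} gives
\[
\varphi(M')=\rho(M')=c\,[k':k]>0.
\]

Now let $X$ be an indecomposable summand of the $\Lambda$-module $M'$, with multiplicity $m$, and let $D=\End X/\rad\End X$. The ring homomorphism $R'\to\End_\Lambda M'\to\mathrm M_m(D)$ kills $\m$. It makes $D^m$ a $k'$-vector space, so $[k':k]\le m\,\delta(X)$. Hence
\[
m\,\rho(X)\le c\,[k':k]\le c\,m\,\delta(X),
\]
and $X$ is one of the $X_i$. This gives $\varphi(M')=0$, a contradiction.
\end{proof}

\subsection{The remote part of the AR quiver}

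The next two lemmas adapt to orders some arguments with additive functions due to Happel-Preiser-Ringel \cite{HPR80} and Zhang \cite{Z91}; compare also Liu \cite{L93}. The \emph{orbit graph} of a translation quiver has the $\tau$-orbits as vertices, two being adjacent when an arrow joins them.

\begin{lemma}\label{periodic}
Let $\Gamma'$ be an infinite connected component of the full subquiver of $\tau$-periodic vertices of $\Gamma$. Then almost all vertices of $\Gamma'$ lie in one cylinder.
\end{lemma}

\begin{proof}
The orbit graph of $\Gamma'$ is infinite, connected and locally finite. So it contains a path $O_0,O_1,\dots$ of distinct orbits, which we may assume to contain no special vertex. Let $\rho_n$ be the mean of $\rho$ on $O_n$. For $n\ge1$ and $X\in O_n$, the module $E_X$ has a summand in $O_{n-1}$ and one in $O_{n+1}$. By \eqref{shift},
\[
2\rho_n=\rho_{n-1}+\rho_{n+1}+w_n,
\]
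where $w_n=0$ if there is no further summand and $w_n\ge1$ otherwise. A positive concave sequence is non-decreasing, so $\sum w_n\le\rho_1-\rho_0$. After dropping initial terms we may assume that all $w_n$ vanish.

Choose arrows $X_1\to X_2\to\cdots$ with $X_n\in O_n$, and $r\ge1$ with $\tau^rX_1=X_1$. As $X_{n+1}$ is the only immediate successor of $X_n$ in $O_{n+1}$, we get $\tau^rX_n=X_n$ for all $n$. Thus $Z_{(a,b)}=\tau^{-a}X_{b-a+1}$ is a cylinder of type $(r,r)$, consisting of $O_1,O_2,\dots$.

The remaining orbits form a connected graph. If it were infinite, our path would extend to a two-sided infinite path of distinct orbits. The mean of $\rho$ would be positive and concave along it, hence constant. This contradicts Lemma \ref{growth}(1).
\end{proof}

Call $X\in\ind\C$ \emph{remote} if the modules $\tau^{-n}X$ for $n\ge0$ are all defined, pairwise non-isomorphic and not special. The orbits containing remote modules are the non-periodic orbits without an injective. Extend each of them to a copy of $\Z$, by adjoining formal translates $\tau^nP$ ($n\ge1$) if it contains a projective $P$. The resulting set is the vertex set of a quiver $\Gamma^+$, with an arrow $X\to Y$ when $\Gamma$ has an arrow $\tau^{-j}X\to\tau^{-j}Y$ for all $j\gg0$.

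If $X$ is remote, then $E_{\tau^{-j}X}\cong\tau^{-j}E_X$ for all $j\ge0$ by \eqref{shift}. Since $\Gamma$ is locally finite, no summand of $E_X$ is periodic. Hence the arrows into and out of a remote vertex are the same in $\Gamma^+$ as in $\Gamma$. It follows that $\Gamma^+$ is locally finite, that $\tau$ is an automorphism of $\Gamma^+$ without periodic points, and that there is an arrow $Y\to X$ if and only if there is an arrow $\tau X\to Y$. An orbit of $\Gamma^+$ without special vertices consists of remote modules. So a component of $\Gamma^+$ without special vertices is a component of $\Gamma$.

Call a component of $\Gamma^+$ \emph{directed} if it has no path of positive length from a vertex $X$ to $\tau^rX$ with $r\ge0$.

\begin{lemma}\label{undirected}
A component of $\Gamma^+$ which is not directed has finitely many orbits. There is a cylinder which contains $\tau^{-j}X$ for each of its vertices $X$ and all $j\gg0$.
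\end{lemma}

\begin{proof}
Take a path $X_0\to\dots\to X_s=\tau^rX_0$ with $r\ge0$ and $s\ge1$ as small as possible. Extend it in both directions by $X_{i+s}=\tau^rX_i$. We claim $X_{i-1}\ne\tau X_{i+1}$ for all $i$. For $s=1$ equality would give a periodic vertex. For $s\ge2$ it would give a path of length $s-2$ from $X_{i+1}$ to $\tau^{r+1}X_{i+1}$, hence a periodic vertex or a smaller $s$.

Put $Z_{(a,b)}=\tau^{-b}X_{a-b}$. This family has period $(\alpha,\beta)=(s+r,r)$, and $Z_z$ is remote for $h(z)\gg0$. For such $z$ the claim gives $Z_{z+e_1}\not\cong Z_{z+e_2}$ and an AR sequence
\[
0\to Z_z\to Z_{z+e_1}\oplus Z_{z+e_2}\oplus W_z\to Z_{z+e_1+e_2}\to0.
\]
By \eqref{shift}, whether $W_{(a,b)}$ vanishes depends only on $a-b$ modulo $s$.

Put $\varepsilon(z)=\rho(Z_z)-\rho(Z_{z+e_1})$, so that $\varepsilon(z+e_2)=\varepsilon(z)-\rho(W_z)$. Suppose some $W_z\ne0$. Then $\varepsilon$ tends to $-\infty$ along every column. There are finitely many columns modulo the period, so $\varepsilon(z)<0$ for $h(z)\gg0$. Comparing $(j,j)$ with $(j+s,j)$ gives $\rho(\tau^{-j}X_0)<\rho(\tau^{r-j}X_0)$ for all $j\gg0$, which is impossible for positive integers.

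Thus all $W_z$ vanish. The orbits of $X_0,\dots,X_{s-1}$ are then closed under taking neighbours, so they fill the component. For large $n$, the family $(Z_{z+ne_2})$ is the required cylinder.
\end{proof}

\begin{lemma}\label{section}
Let $\Gamma'$ be a directed component of $\Gamma^+$, and $\Phi\subseteq\ind\C$ a finite set. There are a set $\Sigma$ meeting each orbit of $\Gamma'$ exactly once and a vertex $X_0\in\Sigma$ such that:
\begin{enumerate}
\item $\D=\bigcup_{n\ge0}\tau^{-n}\Sigma$ consists of remote modules outside $\Phi$, and it is closed under successors in $\Gamma$;
\item each vertex of $\Sigma$ has a path inside $\Sigma$ to $X_0$;
\item the immediate predecessors of vertices of $\Sigma$ lie in $\Sigma\cup\tau\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $X_0\in\Gamma'$. Let $\D$ be the set of vertices of $\Gamma'$ with no path to $\tau X_0$, paths of length zero included. It contains $X_0$ and is closed under successors, hence under $\tau^{-1}$. As $\Gamma'$ is connected, every vertex has a path to every orbit. So every orbit meets both $\D$ and its complement, and $\Sigma=\{Y\in\D\mid\tau Y\notin\D\}$ meets it exactly once.

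For $Y\in\Sigma$ there is a path from $\tau Y$ to $\tau X_0$. Its translate from $Y$ to $X_0$ lies in $\Sigma$, which proves (2). If $Y\to X$ with $X\in\Sigma$, the arrows $X\to\tau^{-1}Y$ and $\tau Y\to\tau X$ show that $\tau^{-1}Y\in\D$ and $\tau Y\notin\D$. This proves (3). Only finitely many orbits contain a vertex which is not remote or lies in $\Phi$. So (1) holds after replacing $X_0$ by $\tau^{-j}X_0$ with $j\gg0$.
\end{proof}

\subsection{Directed components}

For $M,N\in\C$, the images of $\rad^n(M,N)$ in $\underline{\Hom}(M,N)$ are constant for $n\gg0$. Let $J(M,N)\subseteq\Hom(M,N)$ be the preimage of this constant value. Then $J$ is an ideal of $\C$, and we put $\hC=\C/J$. For indecomposable $Y$ and $X$, if $\hC(Y,X)\ne0$ then $\Gamma$ has a path from $Y$ to $X$. If $X$ is not projective, then $J(Y,E_X)\to J(Y,X)$ is surjective. So there is an exact sequence
\begin{equation}\label{mesh}
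\hC(Y,\tau X)\to\hC(Y,E_X)\to\rad(Y,X)/J(Y,X)\to0.
\end{equation}

We use the standard theory of hereditary Artin algebras $H$; see \cite[Chapter VIII]{ARS} and \cite{DR76,Ri76}. Write $\tau_H$ for the AR translation, $\kappa$ for the Coxeter transformation of $K_0(\md H)$, and $q([B])=\ell\End B-\ell\Ext^1(B,B)$ for the Euler quadratic form.

\begin{lemma}\label{hereditary}
In Lemma \ref{section} suppose that $\Sigma$ is finite. Put
\[
T=\bigoplus_{X\in\Sigma}X,\qquad H=\hC(T,T),\qquad F=\Hom(T,-)\otimes_{\End T}H.
\]
\begin{enumerate}
\item For $M\in\D$ we have $F(M)=\hC(T,M)$, that is, $J(T,M)=\Hom(T,M)J(T,T)$.
\item $H$ is a connected hereditary Artin algebra of infinite representation type.
\item $F$ induces an equivalence from $(\add\D)/J$ to the category of preprojective right $H$-modules. It sends the AR sequences starting in $\D$ to AR sequences.
\end{enumerate}
\end{lemma}

\begin{proof}
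Enumerate $\D$ in the order $\Sigma,\tau^{-1}\Sigma,\dots$ so that all arrows go forward. For $X\in\D\setminus\Sigma$, the module $\tau X$ and the summands of $E_X$ lie in $\D$ and precede $X$.

(1) The natural map $F\to\hC(T,-)$ is bijective on $\Sigma$. Both functors are right exact on the AR sequences ending in $\D\setminus\Sigma$, so induction applies.

(2) For $X\in\Sigma$ write $E_X=E'\oplus E''$ with $E'\in\add\Sigma$ and $E''\in\add\tau\Sigma$. As $\hC(T,-)$ vanishes outside $\D$, the sequence \eqref{mesh} shows that $\rad F(X)\cong F(E')$ is projective. So $H$ is hereditary. Since $\D$ has no oriented cycle, $\End F(X)=\End X/\rad\End X$. Thus the indecomposable projective $H$-modules form the connected valued quiver $\Sigma$.

Let $\lambda$ be the linear form on $K_0(\md H)$ with $\lambda[FX]=\rho(X)$ for $X\in\Sigma$. The numbers $\rho(\tau^{-n}X)$ and $\lambda(\kappa^{-n}[FX])$ satisfy the same mesh recursion, so they are equal. If $\Sigma$ were Dynkin, $\kappa$ would have finite order and no non-zero fixed vector. The sum of these positive numbers over a period would then be zero. So $\Sigma$ is not Dynkin.

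(3) By (2) and \eqref{shift}, the rule $\tau^{-n}X\mapsto\tau_H^{-n}FX$ for $X\in\Sigma$ identifies $\D$ with the preprojective component of $H$ as a valued translation quiver. Denote this bijection by $X\mapsto P_X$.

Let $X\in\D\setminus\Sigma$. Assume inductively that $FY\cong P_Y$ for all $Y$ preceding $X$, and that $F$ is fully faithful on these objects of $\hC$. The minimal left almost split map starting in $F(\tau X)$ has target isomorphic to $F(E_X)$. By fullness it factors through the radical map $F(\tau X)\to F(E_X)$. The latter is therefore itself minimal left almost split. Hence $FX\cong P_X$, and $F$ preserves the AR sequence ending in $X$.

For $Y$ preceding $X$, \eqref{mesh} now gives $\hC(Y,X)\cong\Hom_H(FY,FX)$. Both $\hC(X,Y)$ and $\Hom_H(P_X,P_Y)$ vanish, as there is no path from $X$ to $Y$. Finally, $\hC(X,X)\to\End P_X$ is a homomorphism of division rings of the same length, by \eqref{val}, so it is bijective.
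\end{proof}

The wild case of the next proof contains a vanishing lemma of Kerner \cite{Ke89}, with the argument of Lukas \cite{Lu91}.

\begin{lemma}\label{regular}
Let $H$ be a connected hereditary Artin algebra of infinite representation type, and $W$ a finitely generated $H$-module without preprojective summands. Let $\mathcal S$ be the set of indecomposable regular modules $N$ with $\Hom(W,N)=0$. Then the functions $\ell\Hom(B,-)$ on $\mathcal S$, for $B$ regular, span an infinite dimensional space modulo the functions of finite support.
\end{lemma}

\begin{proof}
We first find a regular module $B\ne0$ with $q([B])\le0$ and $\Hom(W,B)=0$.

If $H$ is tame, its regular components are pairwise orthogonal tubes, and there are infinitely many of them. (This is well known \cite{CB91}; it also follows from Proposition \ref{nocylinder} applied to $H$.) Let $B$ be the sum of a $\tau_H$-orbit in a tube containing no summand of $W$.

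For the wild case, recall that a non-split sequence $0\to M'\to E\to M''\to0$ satisfies $\ell\End E<\ell\End(M'\oplus M'')$. This has the following consequence.
\begin{itemize}
\item[($*$)] Let $\mathcal E$ be a class of modules closed under extensions and summands. Suppose $M=\bigoplus M_i$ minimizes $\ell\End M$ among the modules of $\mathcal E$ with a given class in $K_0(\md H)$. Then $\Ext^1(M_i,M_j)=0$ for $i\ne j$.
\end{itemize}
Apply ($*$) to the class of all modules and a positive vector on which $q\le0$. We get $\sum q([M_i])\le q([M])\le0$. So some indecomposable $B_0$ has $q([B_0])\le0$, and it is necessarily regular.

Suppose there are non-zero maps $W\to\tau_H^{-n}B_0$ for infinitely many $n$. Their images $I_n$ are regular quotients of $W$, and $\tau_H^nI_n$ embeds in $B_0$ because $\tau_H$ is left exact. So the pairs $([I_n],\kappa^n[I_n])$ take only finitely many values, and some $[I_n]$ is $\kappa$-periodic. The sum of its $\kappa$-orbit is a non-zero, non-negative vector in the radical of $q$. No such vector exists for a connected wild algebra. Hence $B=\tau_H^{-n}B_0$ will do for $n\gg0$.

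Next let $\mathcal E(B)$ be the class of summands of iterated extensions of $B$. It is closed under extensions and consists of regular modules. It contains infinitely many indecomposable modules. Indeed, suppose not, and apply ($*$) to the class $n[B]$. An indecomposable summand of $M$ with self-extensions occurs only once, so $\ell\Ext^1(M,M)$ is bounded independently of $n$. But $\ell\Ext^1(M,M)\ge\ell\End M$, which tends to infinity.

Finally, use the first step repeatedly to choose $B_1,B_2,\dots$ as above, with
\[
\Hom(W\oplus B_1\oplus\dots\oplus B_{i-1},B_i)=0.
\]
The indecomposable modules of $\mathcal E(B_i)$ form an infinite subset of $\mathcal S$. On this subset $\Hom(B_j,-)$ vanishes for $j<i$, while $\Hom(B_i,-)$ vanishes nowhere. So the functions $\ell\Hom(B_i,-)$ are linearly independent modulo functions of finite support.
\end{proof}

We extend functions $g\colon\ind\C\to\Q$ linearly to $\GR$, and call $g$ \emph{almost additive} if $g(r_X)=0$ for almost all $X$. Let $\mathcal V$ be the space of almost additive functions modulo those of finite support.

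\begin{proposition}\label{nodirected}
If $\Gamma^+$ has a directed component with finitely many orbits, then $\mathcal V$ is infinite dimensional.
\end{proposition}

\begin{proof}
Use the notation of Lemma \ref{hereditary}, and put $\D_n=\tau^{-n}\D$ and $T_n=\tau^{-n}T$. Consider the coherent functor
\[
G(M)=\overline M\oplus\Ext^1(T,M),
\]
whose values have finite length. Choose $n$ so that $G$ is exact on all AR sequences starting in $\D_n$. Let $G_j\subseteq G$ be the subfunctor generated by $J(T_n,T_n)^jG(T_n)$. It is coherent, and it is zero for $j\gg0$. By the choice of $n$, we have $G_0=G$ on $\D_n$. Lemma \ref{hereditary}(1), applied to $\tau^{-n}\Sigma$, shows that each $G_j/G_{j+1}$ kills the morphisms in $J$ between modules of $\D_n$.

Choose $m\ge n$ so that all $G_j/G_{j+1}$ are exact on the AR sequences starting in $\D_m$. The functor $\tau_H^mF$ is an equivalence from $(\add\D_m)/J$ to the preprojective modules. Through it, $G_j/G_{j+1}$ becomes a functor $Q_j$ on preprojective modules which is exact on AR sequences. Put $V_j=Q_j(H)$. Induction along the AR sequences shows that, for every preprojective $P$, the natural map $P\otimes_HV_j\to Q_j(P)$ is bijective and $\Tor_1^H(P,V_j)=0$. Let $W_j=\tau_H^{-1}DV_j$, where $D$ is the Matlis duality. The AR formula gives
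\[
\Tor_1^H(-,V_j)\cong\Hom_H(W_j,-).
\]
Hence $W=\bigoplus_jW_j$ has no preprojective summand. Let $\mathcal S$ be as in Lemma \ref{regular}.

For $N\in\mathcal S$, choose $f\colon T'\to T''$ in $\add T_m$ such that $\tau_H^mF(f)$ is a projective resolution of $N$. The kernel of $(G_j/G_{j+1})(f)$ is $\Tor_1^H(N,V_j)=0$ for every $j$. So $G(f)$ is injective. By Lemma \ref{Maranda}(1) we obtain an exact sequence
\[
0\to T'\xrightarrow{f}T''\to M\to0
\]
in $\C$. It stays exact under $\Hom(T,-)$ because $\Ext^1(T,f)$ is injective. Since $\tau_H^{-1}$ is right exact, $F(M)\cong\Coker F(f)\cong\tau_H^{-m}N$. Thus some indecomposable summand $M_N$ of $M$ satisfies $F(M_N)\cong\tau_H^{-m}N$. In particular, $N\mapsto M_N$ is an injection $\mathcal S\to\ind\C$.

For a regular module $B$, the functor $\Hom_H(\tau_H^{-m}B,F(-))$ is coherent. Its length is almost additive by Lemma \ref{coherent}, and it takes the value $\ell\Hom_H(B,N)$ at $M_N$. Lemma \ref{regular} completes the proof.
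\end{proof}

\begin{proof}[Proof of Theorem \ref{quiver}]
The hypotheses hold for $\Lambda^{\op}$ too, by duality. By \eqref{shift}, a component of the periodic part of $\Gamma$ either contains a special vertex or is a component of $\Gamma$. So the periodic part has finitely many components. Apply Lemma \ref{periodic} to them, and Lemmas \ref{undirected} and \ref{section} to both $\Lambda$ and $\Lambda^{\op}$. We find that $\ind\C$ is the union of a finite set and finitely many pieces of the following kinds: cylinders, sets $\D$ with $\Sigma$ finite, and the duals of such pieces for $\Lambda^{\op}$.

We claim that $\mathcal V$ is finite dimensional. Consider finitely many almost additive functions, and work far enough out in a piece that they all vanish on its AR relations. On $\D$, a linear combination which vanishes on $\tau^{-n}\Sigma$ vanishes on all of $\tau^{-n}\D$. On a cylinder, a combination which vanishes on $\alpha+\beta$ consecutive levels vanishes on all higher levels. So each piece contributes at most $|\Sigma|$ or $\alpha(\alpha+\beta)$ dimensions, which proves the claim.

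By Proposition \ref{nodirected} for $\Lambda$ and $\Lambda^{\op}$, all the pieces are cylinders or their duals. By Lemma \ref{growth}, for each $c$ only finitely many indecomposable objects then satisfy $\rho\le c\,\delta$. Proposition \ref{nocylinder}, again for $\Lambda$ and $\Lambda^{\op}$, shows that there are no pieces at all. Hence $\ind\C$ is finite.
\end{proof}

\section{Proof of Theorem \ref{main}}

As in \cite{H17}, we evaluate non-negative functions on the relation of a syzygy sequence $0\to\Omega M\to P\to M\to0$. The first application removes the hypothesis on the singular locus.

\begin{lemma}\label{isolated}
Let $\Lambda$ be any $R$-order. If $\EXR\otimes\Q=\ARR\otimes\Q$, then $\Lambda$ is an isolated singularity.
\end{lemma}

\begin{proof}
Let $\p\ne\m$ be a prime. The class of an AR sequence in $\Ext^1$ is killed by $\m$, so the sequence splits at $\p$. Hence the function
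\[
g(M)=\ell_{R_\p}\Ext^1_{\Lambda_\p}(M_\p,\Lambda_\p/\rad\Lambda_\p)
\]
vanishes on $\ARR$, and therefore on $\EXR$. This gives $g(M)+g(\Omega M)=0$ for $M\in\C$. So $g(M)=0$, and $M_\p$ is projective.
\end{proof}

The functions we need next are provided by a version of Liu's argument on degrees of irreducible maps \cite{L92}.

\begin{lemma}\label{Green}
Let $\Lambda$ be an isolated singularity, and suppose that $\Sigma$ is infinite in Lemma \ref{section}. For $Y\in\Sigma$ put $g_Y=\ell\,\hC(Y,-)$. Then $g_Y$ vanishes outside $\D$, we have $g_Y(r_X)=0$ for all non-projective $X\ne Y$, and $g_Y(X_0)>0$.
\end{lemma}

\begin{proof}
The first assertion holds because $\D$ is closed under successors. For the second, we show that the first map in \eqref{mesh} is injective. Suppose that $f_0\ne0$ lies in its kernel, and put $N_0=\tau X$. Then $N_0\in\D$. The orbit graph of $\Gamma'$ is infinite, connected and locally finite. So $\Gamma^+$ has an infinite path $\cdots\to N_2\to N_1\to N_0$ through distinct orbits.

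We construct $0\ne f_j\in\hC(Y,N_j)$ and irreducible maps $w_j\colon N_j\to\tau^{-1}N_{j+1}$ with $w_jf_j=0$ in $\hC$. For $w_0$ take a component of $N_0\to E_X$. Given $f_j$ and $w_j$, write the AR sequence ending in $\tau^{-1}N_{j+1}$ as
\[
0\to N_{j+1}\to N_j\oplus E'\xrightarrow{(w_j,\,*)}\tau^{-1}N_{j+1}\to0.
\]
By \eqref{mesh}, $(f_j,0)$ is the image of some $f_{j+1}\in\hC(Y,N_{j+1})$. This map is non-zero, so $N_{j+1}\in\D$ is remote. Its immediate successor $\tau^{-1}N_{j+2}$ is different from $N_j$, and is therefore a summand of $E'$. The corresponding component of $N_{j+1}\to E'$ serves as $w_{j+1}$.

Thus $f_0$ factors through $j$ irreducible maps for every $j$. By the definition of $J$ we get $f_0=0$, a contradiction.

Finally, $g_Y(Y)>0$. For $X\in\Sigma\setminus\{Y\}$ we have $g_Y(\tau X)=0$, so $g_Y(X)=g_Y(E_X)$. Hence $g_Y$ stays positive along a path in $\Sigma$ from $Y$ to $X_0$.
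\end{proof}

\begin{proposition}\label{finite}
Let $\Lambda$ be an isolated singularity such that $\EXR/\ARR$ has finite rank. Then $\Gamma$ has finitely many components and finitely many non-periodic orbits.
\end{proposition}

\begin{proof}
There is a finite set $\Phi\subseteq\ind\C$, containing the indecomposable projectives, such that $\EXR$ lies in the rational span of $\ARR$ and $\Phi$. So for each $M\in\C$ there is a finite sum
\begin{equation}\label{syzygy}
[M]+[\Omega M]=\sum_Xa_Xr_X+\sum_{L\in\Phi}b_L[L]\qquad(a_X,b_L\in\Q).
\end{equation}
Suppose that a component of $\Gamma$ does not meet $\Phi$. Let $g$ equal $\rho$ on this component and $0$ elsewhere. Then $g$ kills the right side of \eqref{syzygy}, but it is positive on the left side if $M$ lies in the component. So every component meets $\Phi$, and $\Gamma$ has finitely many components. The same is then true of $\Gamma^+$, since each of its components contains a special vertex or is a component of $\Gamma$.

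Suppose that a component of $\Gamma^+$ has infinitely many orbits. It is directed by Lemma \ref{undirected}. Take $\Sigma$ and $X_0$ from Lemma \ref{section} for our set $\Phi$, and consider \eqref{syzygy} for $M=X_0$. Since $\Sigma$ is infinite, some $Y\in\Sigma$ has $a_Y=0$. By Lemma \ref{Green}, $g_Y$ kills the right side and is positive on the left side, a contradiction.

Thus $\Gamma^+$ has finitely many orbits. Every other non-periodic orbit of $\Gamma$ contains an injective object, and there are only finitely many of those.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (2) follows from Proposition \ref{finite} and Theorem \ref{quiver}. Under the hypothesis of (1), $\Lambda$ is an isolated singularity by Lemma \ref{isolated}, and $\EXR/\ARR$ has rank zero. So (1) follows from (2).
\end{proof}

\begin{remark}
Theorem \ref{main}(2) fails for non-isolated singularities. Let $\Lambda=R=\mathbb C[[x,y]]/(x^2)$. The indecomposable objects of $\C$ are $R/(x)$ and the ideals $I_n=(x,y^n)$ for $n\ge0$ (see \cite[Chapter 6]{Y90}). The AR sequences are $0\to I_n\to I_{n-1}\oplus I_{n+1}\to I_n\to0$ for $n\ge1$. Hence $\GR/\ARR\cong\Z^3$, while $K_0(\C)\cong\Z$. So $\EXR/\ARR\cong\Z^2$, although $R$ has infinite representation type.
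\end{remark}

\begin{thebibliography}{99}

\bibitem{A84} M. Auslander, \emph{Relations for Grothendieck groups of Artin algebras}, Proc. Amer. Math. Soc. \textbf{91} (1984), 336--340.

\bibitem{A86} M. Auslander, \emph{Isolated singularities and existence of almost split sequences}, Lecture Notes in Math. \textbf{1178}, Springer, 1986, 194--242.

\bibitem{AB89} M. Auslander and R.-O. Buchweitz, \emph{The homological theory of maximal Cohen-Macaulay approximations}, M\'em. Soc. Math. France \textbf{38} (1989), 5--37.

\bibitem{AR86} M. Auslander and I. Reiten, \emph{Grothendieck groups of algebras and orders}, J. Pure Appl. Algebra \textbf{39} (1986), 1--51.

\bibitem{ARS} M. Auslander, I. Reiten and S. O. Smal\o, \emph{Representation theory of Artin algebras}, Cambridge University Press, 1995.

\bibitem{B81} M. C. R. Butler, \emph{Grothendieck groups and almost split sequences}, Lecture Notes in Math. \textbf{882}, Springer, 1981, 357--368.

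\bibitem{CT26} W. Chang and Q. Tang, \emph{Infinitely many components in Auslander--Reiten quivers of representation-infinite algebras over perfect fields}, arXiv:2607.24466.

\bibitem{CB91} W. Crawley-Boevey, \emph{Regular modules for tame hereditary algebras}, Proc. London Math. Soc. \textbf{62} (1991), 490--508.

\bibitem{DR76} V. Dlab and C. M. Ringel, \emph{Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. \textbf{6} (1976), no. 173.

\bibitem{E19} H. Enomoto, \emph{Relations for Grothendieck groups and representation-finiteness}, J. Algebra \textbf{539} (2019), 152--176; arXiv:1806.07650.

\bibitem{GO08} O. Gabber and F. Orgogozo, \emph{Sur la $p$-dimension des corps}, Invent. Math. \textbf{174} (2008), 47--80.

\bibitem{HPR80} D. Happel, U. Preiser and C. M. Ringel, \emph{Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules}, Lecture Notes in Math. \textbf{832}, Springer, 1980, 280--294.

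\bibitem{H17} N. Hiramatsu, \emph{Relations for Grothendieck groups of Gorenstein rings}, Proc. Amer. Math. Soc. \textbf{145} (2017), 559--562; arXiv:1604.06530.

\bibitem{I08} O. Iyama, \emph{Auslander-Reiten theory revisited}, arXiv:0803.2841.

\bibitem{IT16} S. B. Iyengar and R. Takahashi, \emph{Annihilation of cohomology and strong generation of module categories}, Int. Math. Res. Not. (2016), 499--535; arXiv:1404.1476.

\bibitem{J72} C. U. Jensen, \emph{Les foncteurs d\'eriv\'es de $\varprojlim$ et leurs applications en th\'eorie des modules}, Lecture Notes in Math. \textbf{254}, Springer, 1972.

\bibitem{Ke89} O. Kerner, \emph{Tilting wild algebras}, J. London Math. Soc. \textbf{39} (1989), 29--47.

\bibitem{Ko17} T. Kobayashi, \emph{Syzygies of Cohen-Macaulay modules and Grothendieck groups}, J. Algebra \textbf{490} (2017), 372--379; arXiv:1607.06189.

\bibitem{Kr98} H. Krause, \emph{Generic modules over Artin algebras}, Proc. London Math. Soc. \textbf{76} (1998), 276--306.

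\bibitem{L92} S. Liu, \emph{Degrees of irreducible maps and the shapes of Auslander-Reiten quivers}, J. London Math. Soc. \textbf{45} (1992), 32--54.

\bibitem{L93} S. Liu, \emph{Semi-stable components of an Auslander-Reiten quiver}, J. London Math. Soc. \textbf{47} (1993), 405--416.

\bibitem{Lu91} F. Lukas, \emph{Infinite-dimensional modules over wild hereditary algebras}, J. London Math. Soc. \textbf{44} (1991), 401--419.

\bibitem{M89} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1989.

\bibitem{P86} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem{Ri76} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976), 269--302.

\bibitem{Y90} Y. Yoshino, \emph{Cohen-Macaulay modules over Cohen-Macaulay rings}, London Math. Soc. Lecture Note Ser. \textbf{146}, Cambridge University Press, 1990.

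\bibitem{Z91} Y. Zhang, \emph{The structure of stable components}, Canad. J. Math. \textbf{43} (1991), 652--672.

\bibitem{ZZ26} P. Zhou and B. Zhu, \emph{Auslander--Reiten relations and local finiteness in extriangulated categories}, arXiv:2611.16277.

\end{thebibliography}

\end{document}
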